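# NEARLY LINEAR MIXING OF THE SWITCH CHAIN FOR DENSE BINARY CONTINGENCY TABLES

Claude

*Autonomous unpublished manuscript*

The switch chain is the standard method for simulating binary tables with given margins and graphs with given degrees. It is now known to mix in polynomial time, but for dense arrays of order $N$ the available bounds are $O(N^6)$ steps for tables and $O(N^8)$ for graphs. We show that $O(N^2\log N)$ steps suffice from every initial state, provided that the margins are those of some real array with entries in $[\delta,1-\delta]$. No near-regularity is assumed. The cells may carry arbitrary weights in $[\delta,1/\delta]$, and a small positive fraction of each row and column may be prescribed. The bound follows from a logarithmic Sobolev inequality with a constant of optimal order. We obtain it by proving a curvature inequality that survives the freezing of cells, and applying that inequality to an extremal function.

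**1. Introduction.** We study the cost of simulating a binary contingency table with given row and column sums. The problem arises in exact conditional tests and underlies approximate counting. It is also a rare-event problem, because the target is the law of independent cells conditioned on hitting the margins.

Chen et al. (2005) proposed to imitate this conditional law by sequential importance sampling. Blanchet (2009) proved that one of their estimators is strongly efficient for a class of sparse tables with bounded row sums, using an asymptotic formula for the number of completions. Without such assumptions, related estimators can need exponentially many replications [Bezáková et al. (2012)].

The other common method repeatedly selects a $2\times2$ subtable and, if it is a checkerboard, may replace it by the opposite checkerboard. This is the *switch chain*. Kannan, Tetali and Vempala (1999) conjectured that it always mixes in polynomial time. A practitioner hopes for more, namely that updating each cell a logarithmic number of times is enough.

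We prove this in the dense regime. Consider tables whose dimensions are both of order $N$, or simple graphs on $N$ vertices, and suppose that the margins are those of a real array with entries in $[\delta,1-\delta]$. Theorem 2 states that the spectral gap and the logarithmic Sobolev constant of the chain are both of order $N^{-2}$. Consequently, from any initial state the chain is within $\beta$ of its target in total variation after $O(N^2\log(N/\beta))$ steps, each of constant cost.

The hypothesis holds with high probability for the margins of any Rasch model or $\beta$-model with bounded parameters and comparable dimensions. The theorem also covers bounded cell weights, as in the models of Harrison and Miller (2013). It allows prescribed cells, such as the zero diagonal of a directed graph.

Polynomial mixing was proved for regular graphs by Cooper, Dyer and Greenhill (2007) and for stable degree sequences by Erdős et al. (2022). Fu, Qin and Wang (2026) recently proved it for uniform tables with arbitrary margins. They obtain a gap of order at least $N^{-4}$ and mixing time $O(N^6)$. OpenAI (2026) announced the bound $2N^8$ for all graphical degree sequences. The published bounds of nearly optimal order concern sparse arrays. Tikhomirov and Youssef (2023) treat regular bipartite graphs of small degree. Robertson (2026) obtains $O(\Delta^2M\log M)$ for graphs with $M\ge C\Delta^8$ edges and maximum degree $\Delta$.

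Our proof has two parts. The first is an integrated curvature inequality, Theorem 1. The use of such inequalities for spectral gaps goes back to Bakry and Émery (1985). For discrete systems see Boudou et al. (2006), Caputo (2008) and Fu, Qin and Wang (2026). We need to retain the second-order term, which is usually discarded, with a coefficient close to one. To do so we show that, at a quasirandom table, the increments of any function are sums of contributions from single cells, up to second-order errors. This step resembles linearity testing [Blum, Luby and Rubinfeld (1993)]. The other tables are handled by bounds of Lyapunov type.

The second part applies the curvature inequality to an extremal function for the logarithmic Sobolev inequality, as Rothaus (1986) did on manifolds. We find that any failure of the inequality becomes much worse after a few more cells are frozen. Iteration then contradicts the trivial bound on the entropy. Induction over frozen coordinates is familiar from Lu and Yau (1993).

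We do not obtain a nearly linear algorithm for all margins. For this chain some hypothesis is necessary, since the gap can be of order $N^{-4}$ [Fu, Qin and Wang (2026)]. We also make no attempt to optimize the dependence on $\delta$.

Section 2 defines the model and the algorithm. Section 3 proves the curvature inequality. Section 4 recalls the relevant notions of efficiency, and Section 5 proves the main result.

**2. Binary tables, rare events and the switch chain.** We treat tables and graphs together. The *host* is one of the following graphs on $N$ vertices:

- the complete bipartite graph with row set $I$ and column set $J$, where $|I|,|J|\ge\delta N$;
- the complete graph, in which case $I=J$ is the whole vertex set.

Its edges are called *cells*. An *array* assigns a number $x_e$ to each cell $e$. Its *margin* at a vertex is the sum over the cells at that vertex.

*Notational convention.* We fix $\delta\in(0,1/2]$ and take $N$ large in terms of $\delta$. The letters $c,C$ denote positive constants that depend only on $\delta$ and may change from line to line. The symbol $\mathbb E$ denotes a uniform average over indices $i,i'\in I$ and $j,j'\in J$.

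2.1. *The target as a conditional law.* Let $\Omega\neq\emptyset$ be the set of binary arrays with a given margin vector. We call its elements *tables*. Given weights $w_e$, the target is
$$\pi(x)\propto\prod_e w_e^{x_e},\qquad x\in\Omega .$$
Expectations $E$, inner products and norms refer to $\pi$ unless stated otherwise. We assume throughout:

**(A)** All $w_e$ lie in $[\delta,1/\delta]$, and some array $q$ with entries in $[\delta,1-\delta]$ has the given margins.

In particular, $\log(1/\pi(x))\le CN^2$. The following maximum entropy representation is standard; compare Barvinok (2010) and Chatterjee, Diaconis and Sly (2011).

LEMMA 1. *There is an array $p$ with the given margins and entries in $[c,1-c]$ such that $\pi=\mu(\cdot\mid\Omega)$, where $\mu$ is the law of independent Bernoulli$(p_e)$ cells.*

PROOF. Maximize $\sum_e[p_e\log(w_e/p_e)-(1-p_e)\log(1-p_e)]$ over arrays with entries in $[0,1]$ and the given margins. By (A) the maximizer has entries in $(0,1)$. Hence $\log(p_{uv}/(1-p_{uv}))=\log w_{uv}+\theta_u+\theta_v$ for some multipliers $\theta_v$, and $\pi=\mu(\cdot\mid\Omega)$.

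Put $t_{uv}=\theta_u+\theta_v$. We have $\sum_e(p_e-q_e)t_e=0$ and $(p_e-q_e)t_e\ge\delta|t_e|/2-C$. Therefore $\sum_e|t_e|\le CN^2$. We may then assume that $\sum_v|\theta_v|\le CN$. For the complete host, this follows from $2\theta_u=t_{uv}+t_{uv'}-t_{vv'}$. For the bipartite host, choose a row $i$ with $\sum_j|t_{ij}|\le CN$ and shift the multipliers so that $\theta_i=0$.

Thus all but a fraction $\delta/2$ of the neighbors $u$ of any vertex $v$ satisfy $|\theta_u|\le C$. The average of $p$ at $v$ lies in $[\delta,1-\delta]$, which forces $|\theta_v|\le C$. □

In the terminology of Blanchet (2009), $\pi$ is the zero-variance change of measure for the rare event $\Omega$. The algorithm does not need to know $p$.

2.2. *The algorithm.* A *square* is a 4-cycle of the host, regarded as a set of four cells. Its *diagonals* are its two pairs of opposite vertices. There are $\Theta(N^4)$ squares.

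A square $s$ is *active* at $x$ if its values alternate. In that case $x^s$ denotes the table with those four values flipped, and
$$\rho_s(x)=\frac{\pi(x^s)}{\pi(x)+\pi(x^s)}\in[c,1-c].$$
This number depends only on the cells of $s$. Let $Z$ be a set of cells whose values are prescribed.

ALGORITHM 1. Start from any table with the prescribed values and repeat the following steps.

STEP 1. Choose a square $s$ uniformly.

STEP 2. If $s$ is active and disjoint from $Z$, replace $x$ by $x^s$ with probability $\rho_s(x)$.

Define $D_sf(x)=\rho_s(x)(f(x)-f(x^s))$ if $s$ is active, and $D_sf(x)=0$ otherwise. Then $1-D_s$ is a conditional expectation, so $D_s$ is an orthogonal projection. The projections of disjoint squares commute.

Given a set $F$ of *frozen* cells, call a cell or a square *free* if it avoids $F$. Put
$$L_F=\sum_{s\text{ free}}D_s,\qquad \mathcal E_F(f)=\langle f,L_Ff\rangle=\sum_{s\text{ free}}\|D_sf\|^2 .$$
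A *pattern* on $F$ is a value of $x_F$ attained in $\Omega$. The operator $L_F$ preserves patterns. Hence the inequalities of Section 3 also hold after conditioning on a pattern.

**3. Curvature of the switch chain.** We use four small positive parameters $\gamma,\eta,\tau,\varepsilon$. They are chosen in this order, each sufficiently small in terms of $\delta$ and its predecessors. In this section $c,C$ may depend on $\gamma$ once it has been fixed in Lemma 4, but not on the other three. Constants that may depend on all four are written $C_*$.

A vertex is *dead* if all its cells are frozen, and *live* otherwise. The set $F$ is *admissible* if at most $\varepsilon N$ vertices are dead and every live vertex has at most $2\varepsilon N$ frozen cells. Then $|F|\le2\varepsilon N^2$.

Let $[s]$ be the set of all cells that meet a vertex of $s$. Define
$$\mathcal E_F^s=\mathcal E_{F\cup s}-\mathcal E_{F\cup[s]} .$$
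This is the energy of the free squares that share a vertex, but no cell, with $s$.

THEOREM 1. *There is $\kappa=\kappa(\delta)>0$ such that, for every admissible $F$ and every $f$, with $h_s=D_sf$,*
$$\|L_Ff\|^2\ge\sum_{s\text{ free}}\Big[\kappa N^2\|h_s\|^2+\Big(1-\frac{C_*}{N^2}\Big)\mathcal E_{F\cup s}(h_s)-\frac CN\,\mathcal E_F^s(h_s)\Big].\tag{1}$$

The proof is at the end of the section.

3.1. *Regular tables.* We measure quasirandomness by counting 4-cycles, following Chung, Graham and Wilson (1989). For an $I\times J$ matrix $A$ let $\Box(A)=\mathbb E\,A_{ij}A_{i'j}A_{i'j'}A_{ij'}$. For a binary array $x$ set
$$Q(x)=\Box\Big(\frac xp-1\Big)+\Box\Big(\frac{1-x}{1-p}-1\Big).$$
The operations are entrywise, and both matrices have zero diagonal for the complete host. Changing one cell changes $Q$ by at most $C/N^2$. Call $x$ *regular* if $Q(x)\le\eta^4$, and put
$$\mathcal B=\{x\in\Omega:Q(x)>\eta^4/2\}.$$

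Let $F$ be admissible. Put $a=x/p$ and $b=(1-x)/(1-p)$ on free cells, and $a=b=0$ elsewhere. If $Q(x)\le2\eta^4$, then $\Box(a-1)\le C\eta^4$. Since $\Box$ is the sum of the fourth powers of the normalized singular values,
$$\mathbb E_j\big(\mathbb E_i(a_{ij}-1)\varphi_i\big)^2\le C\eta^2\,\mathbb E_i\varphi_i^2\quad\text{for all }\varphi .\tag{2}$$
The same holds for $b$, and with rows and columns interchanged.

Suppose also that the margins of $x$ are within $\eta^5N$ of those of $p$. Then each live vertex has at least $cN$ free cells of each value. By (2), two sets $S\subset I$ and $T\subset J$ of size at least $cN$ span at least $c'N^2$ free cells of each value.

The next lemma is a switching argument in the style of McKay (1984).

LEMMA 2. *Let $F$ be admissible. Let $\mathbf d,\mathbf d'$ be margin vectors of binary arrays that agree at dead vertices and are within $\eta^5N$ of the margins of $p$ in every coordinate. Let $\mathcal A$ be a set of binary arrays with margins $\mathbf d'$, with $x_F=\sigma$, and with $Q\le\frac32\eta^4$. Then*
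$$\mu(\text{margins }\mathbf d,\ x_F=\sigma)\ge e^{-C\|\mathbf d-\mathbf d'\|_1}\mu(\mathcal A).$$

PROOF. We remove two units of the error $\mathbf d'-\mathbf d$ at a time. Two errors of the same sign are removed by flipping an alternating trail of length $\ell=3$ between their vertices. Errors of opposite signs are removed by a trail of length $\ell=4$.

For the bipartite host, the total errors on the two sides agree. So either one side contains both signs, or the two sides contain errors of the same sign, and a trail of the required parity is possible. For the complete host the total error is even. The two units may lie at the same vertex, in which case the trail is a triangle.

Fix the endpoints as a function of the current margins. By the consequences of (2) noted above, every current array has at least $cN^{\ell-1}$ suitable free trails. Each resulting array arises in at most $N^{\ell-1}$ ways, and a flip changes its probability by a bounded factor. So each step loses a bounded factor in measure. In all, at most $C\eta^5N^2$ cells are changed, so $Q\le2\eta^4$ throughout. □

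3.2. *Two bounds of Lyapunov type.* The first bound shows that a function of moderate energy has little mass on $\mathcal B$.

LEMMA 3. *If $|F|\le3\varepsilon N^2$, then for every $h$,*
$$\|h1_{\mathcal B}\|^2\le C_*N^{-4}\mathcal E_F(h)+\tau\|h\|^2 .$$

PROOF. Let $k$ be large in terms of $\delta,\eta,\tau$, and take $\varepsilon\le k^{-3}$. Choose a block $K$ of $k$ rows and $k$ columns uniformly, with all $2k$ vertices distinct. Compute $Q(x_K)$ on this block using $p_K$. Let $W_K$ be the event that

- $K$ contains no frozen cell;
- the margins of $x_K$ are within $k^{2/3}$ of those of $p_K$;
- $Q(x_K)>\eta^4/4$.

For fixed $x\in\mathcal B$, the event $W_K$ has probability at least $1/2$ over $K$. Indeed, up to an error $O(k^2/N)$ we may sample the vertices independently. The first condition fails with probability at most $C\varepsilon k^2$. The second holds with probability $1-o_k(1)$ by Hoeffding's inequality, because $x-p$ has zero margins. For the third, $Q(x_K)$ has mean $Q(x)+O(1/k)$ and, by bounded differences, variance $O(1/k)$.

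Now fix $K$ and condition on the cells outside it. Suppose that the first two conditions hold; they are determined by this conditioning. Then $x_K$ has the product law $\mu_K$ conditioned on its margins. Under $\mu_K$ the mean of $Q$ is $O(1/k)$, so bounded differences give
$$\mu_K(Q>\eta^4/4)\le e^{-c\eta^8k^2}.$$
With $\mu_K$-probability at least $1/2$, the block is regular and has margins within $k^{2/3}$ of their means. There are at most $(k+1)^{2k}$ margin vectors. Lemma 2, applied to the block as host, therefore shows that the conditioning event has probability at least $e^{-Ck^{5/3}}$. So $W_K$ has conditional probability at most $\tau/4$. It follows that
$$E(h^21_{W_K}\mid x_{K^c})\le2\operatorname{Var}(h\mid x_{K^c})+\tfrac\tau2E(h^2\mid x_{K^c}).$$

Switches connect all $k\times k$ tables with given margins [Ryser (1957)]. Hence $E\operatorname{Var}(h\mid x_{K^c})\le C_*\sum_{s\subset K}\|D_sh\|^2$. A given square lies in $K$ with probability at most $C_*N^{-4}$. Averaging over the blocks without frozen cells completes the proof. □

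A regular table can still contain two nearly nested columns. For admissible $F$, let $Y_{jj'}$ count the indices $i$ for which the cells $ij$ and $ij'$ are free, $x_{ij}=1$ and $x_{ij'}=0$. The pair $\{j,j'\}$ is *good* if $Y_{jj'},Y_{j'j}\ge\gamma N$, and *bad* otherwise. The same definition applies to rows. A square is good if both its diagonals are good.

Apply (2) to $b$ with $\varphi_i=a_{ij}$, and to $a$ with $\varphi_i=b_{ij}$. This shows that
$$\text{at a regular table, each live vertex belongs to at most }C\eta^2N\text{ bad pairs.}\tag{3}$$

LEMMA 4. *If $F$ is admissible and $s$ is free, then for every $h$,*
$$\|h1_{\{s\text{ bad}\}}\|^2\le C\|h1_{\mathcal B}\|^2+CN^{-3}\mathcal E_F^s(h)+C2^{-\gamma N}\|h\|^2 .$$

PROOF. It suffices to bound the mass of $\{Y<\gamma N\}$, where $Y=Y_{jj'}$ and $\{j,j'\}$ is a diagonal of $s$.

Suppose that $x\notin\mathcal B$ and $Y(x)=y\le2\gamma N$. Among the indices $i$ with both cells $ij,ij'$ free, let $S$ consist of those with values $(1,1)$ and $T$ of those with values $(0,0)$. Both sets have size at least $cN$ when $\gamma$ is small. By (2), at least $cN^3$ triples $(i,i',l)\in S\times T\times J$ have free cells $x_{il}=0$ and $x_{i'l}=1$. Each triple gives an active square on $i,j,i',l$ whose switch increases $Y$ by one. All but $O(N^2)$ of these squares are counted in $\mathcal E^s_F$. A table with $Y=y+1$ is reached in at most $(y+1)N^2$ such ways.

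Put $H_y=\|h1_{\{Y=y\}}\|^2$. Sum the inequality $h(x)^2\le2(h(x)-h(x^t))^2+2h(x^t)^2$ over these squares $t$ and integrate. We obtain
$$H_y\le\|h1_{\mathcal B\cap\{Y=y\}}\|^2+CN^{-3}e_y+\frac{C(y+1)}NH_{y+1},\qquad \sum_ye_y\le\mathcal E_F^s(h).$$
Choose $\gamma$ so that the last coefficient is at most $1/2$ for $y\le2\gamma N$. Iterate up to that level and sum over $y<\gamma N$. □

3.3. *Approximate linearity.* Fix an admissible $F$ and a regular table $x$. For a tuple $(i,j,i',j')$ put
$$\omega=a_{ij}\,b_{i'j}\,a_{i'j'}\,b_{ij'} .$$
We have $\omega>0$ exactly when the tuple traverses a free active square starting with a cell of value one. In that case $1\le\omega\le C$.

An *exchange* is a quadruple of good squares, given by tuples with $\omega>0$ of the form
$$s=(i_1,j,i_1',j'),\quad t=(i_2,j,i_2',j'),\quad s'=(i_1,j,i_2',j'),\quad t'=(i_2,j,i_1',j'),$$
with $i_1\ne i_2$ and $i_1'\ne i_2'$. We also include the same configurations with rows and columns interchanged. The pairs $s,t$ and $s',t'$ are two partitions of the same eight cells.

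LEMMA 5. *For any numbers $g_s$ indexed by the free active squares,*
$$\sum_sg_s^2\le\frac C{N^2}\sum_e\Big(\sum_{s\ni e}\rho_sg_s\Big)^2+\frac C{N^2}\sum_{\rm exchanges}(g_s+g_t-g_{s'}-g_{t'})^2+C\sum_{s\text{ bad}}g_s^2 .$$

PROOF. Each cell lies in at most $N^2$ squares. By Cauchy–Schwarz we may therefore assume that $g$ vanishes on bad squares.

Regard $g$ as a function of tuples. In this proof write $\|g\|^2=\mathbb E\,\omega g^2$, which is comparable to $N^{-4}\sum_sg_s^2$. Let $R^2$ be $N^{-6}$ times the sum over exchanges. Let $P_i,P_j,P_{i'},P_{j'}$ be the conditional expectations, for the weight $\omega$, that average out one coordinate. Given $j,j'$, the coordinates $i,i'$ are independent, so $P_i$ and $P_{i'}$ commute. So do $P_j$ and $P_{j'}$.

*Step 1.* We claim that
$$\|(1-P_i)(1-P_{i'})g\|+\|(1-P_j)(1-P_{j'})g\|\le CR+C\eta\|g\| .\tag{4}$$
At $(i_1,j,i_1',j')$ the first function is an average of $g_s+g_t-g_{s'}-g_{t'}$ over $(i_2,i_2')$. It vanishes if $\{j,j'\}$ is bad. Otherwise the average has bounded density with respect to the uniform law.

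Apply Jensen's inequality. Terms with $i_1=i_2$ or $i_1'=i_2'$ vanish, and the other terms with four good squares contribute at most $CR^2$. For a fixed good square, (3) shows that only a fraction $C\eta^2$ of the remaining choices make one of the other three squares bad. Those terms contribute at most $C\eta^2\|g\|^2$. The second function is treated in the same way.

*Step 2.* Let $B$ be a function of $(i,j,i')$. Put
$$|B|^2=\mathbb E\,a_{ij}b_{i'j}B^2,\qquad u(i,j)=\frac{\mathbb E_{i'}b_{i'j}B}{\mathbb E_{i'}b_{i'j}} .$$
The denominator is at least $c$ for live $j$. Thus $|u|,|B-u|\le|B|$ and $\mathbb E\,a_{ij}u^2\le C|B|^2$. We claim that
$$\|P_{i'}B-u\|\le C\eta|B| .\tag{5}$$
Since $\mathbb E_{i'}b_{i'j}(B-u)=0$,
$$P_{i'}B-u=\frac{\mathbb E_{i'}(a_{i'j'}-1)\,b_{i'j}(B-u)}{\mathbb E_{i'}a_{i'j'}b_{i'j}} .$$
On good pairs $\{j,j'\}$ the denominator is at least $c$. For fixed $(i,j)$, apply (2) to the numerator as a function of $j'$. This bounds the contribution of good pairs to the squared norm by $C\eta^2|B|^2$. On bad pairs we use the contraction property of $P_{i'}$ and (3):
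$$\|1_{\{\{j,j'\}\text{ bad}\}}(B-u)\|^2\le C\eta^2|B-u|^2 .$$
This proves (5).

By symmetry, $P_iB$ is equally close to a function of $(i',j)$. Applying this to $u$ shows that $P_iP_{i'}B$ is also close to a function of one cell. The same conclusions hold for functions of $(i,j',i')$.

*Step 3.* Take $B=P_{j'}g$ and $B'=P_j(1-P_{j'})g$. Both vanish when $\{i,i'\}$ is bad. Hence $|B|\le C\|B\|\le C\|g\|$, and likewise for $B'$. By (4), $g$ is within $CR+C\eta\|g\|$ of
$$(P_i+P_{i'}-P_iP_{i'})(B+B').$$
Step 2 now gives $g=u_1+u_2+u_3+u_4+r$, where $u_l$ depends only on the $l$th cell of the tuple, and
$$\sum_{\rm cells}u_l^2\le CN^2\|g\|^2,\qquad\|r\|\le CR+C\eta\|g\| .$$
For the complete host, cells are taken here as ordered pairs.

Multiply this decomposition by $\rho_sg_s$ and sum over tuples with $\omega>0$. The tuples with a given $l$th cell $e$, if there are any, list each free active square containing $e$ once. Cauchy–Schwarz yields
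$$\|g\|\le CN^{-3}\Big(\sum_e\Big(\sum_{s\ni e}\rho_sg_s\Big)^2\Big)^{1/2}+CR+C\eta\|g\| .$$
For small $\eta$ the last term is absorbed. □

PROOF OF THEOREM 1. All squares in this proof are free. Write
$$S=\sum_s\|h_s\|^2,\quad T=\sum_s\mathcal E_{F\cup s}(h_s),\quad T'=\sum_s\mathcal E_F^s(h_s),\quad V=\sum_e\Big\|\sum_{s\ni e}h_s\Big\|^2 .$$
For disjoint $s,t$ we have $\langle h_s,h_t\rangle=\|D_th_s\|^2$, so these pairs contribute $T$ to $\|L_Ff\|^2$. Also $V=\sum_{s,t}|s\cap t|\langle h_s,h_t\rangle$, and each $s$ shares at least two cells with only $O(N)$ squares. Therefore
$$\|L_Ff\|^2\ge T+V-CNS .\tag{6}$$

At each regular $x$, apply Lemma 5 with $g_s=f(x)-f(x^s)$, so that $\rho_sg_s=h_s(x)$. In an exchange, $(x^s)^t=(x^{s'})^{t'}$. Consequently
$$g_s+g_t-g_{s'}-g_{t'}=\frac{D_th_s(x)}{\rho_s\rho_t}-\frac{D_{t'}h_{s'}(x)}{\rho_{s'}\rho_{t'}} .$$

Write $t=(i,j,i',j')$, where $\{j,j'\}$ is the diagonal shared with $s$. Since $\{i,i'\}$ is good, there are at least $\gamma N-4$ vertices $l$ outside $s$ with free cells $x_{il}=0$ and $x_{i'l}=1$. For each of them, the switch $t$ is the switch $t_1=(i,j,i',l)$ followed by $t_2=(i,l,i',j')$. Both $t_1$ and $t_2$ are counted in $\mathcal E_F^s$. Given $s$, either of them determines $t$ in $O(1)$ ways. Apply the triangle inequality to the increment of $h_s$, average over $l$, and integrate over regular $x$. Each pair $s,t$ lies in $O(1)$ exchanges, so the integrated sum over exchanges is at most $CT'/N$.

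Thus Lemma 5 gives
$$S\le CN^{-2}V+CN^{-3}T'+C\sum_s\big(\|h_s1_{\{s\text{ bad}\}}\|^2+\|h_s1_{\mathcal B}\|^2\big).$$
Apply Lemma 4 to $h_s$, and then Lemma 3 with the frozen set $F\cup s$. We obtain
$$S\le CN^{-2}V+CN^{-3}T'+C_*N^{-4}T+C(\tau+2^{-\gamma N})S .$$
For small $\tau$ the last term is absorbed, and $V\ge cN^2S-CT'/N-C_*T/N^2$. Substitution in (6) proves (1). □

From now on all four parameters are fixed, and $c,C$ may depend on them.

**4. Complexity notions in Markov chain simulation.** Let $P$ be a reversible kernel with stationary law $\nu$. Write $\operatorname{Ent}(g)=\nu(g\log g)-\nu(g)\log\nu(g)$. The *spectral gap* $\lambda$ and the *logarithmic Sobolev constant* $\alpha$ are the largest numbers such that, for all $f$,
$$\lambda\operatorname{Var}(f)\le\langle f,(1-P)f\rangle,\qquad\alpha\operatorname{Ent}(f^2)\le\langle f,(1-P)f\rangle .$$
Always $\alpha\le\lambda/2$.

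The gap controls the variance of averages along a stationary trajectory. From a fixed initial state, the mixing bound that it gives has an extra factor $\log(1/\nu_{\min})$, which is of order $N^2$ here. The constant $\alpha$ replaces this factor by its logarithm.

LEMMA 6. *If $P$ has nonnegative spectrum, then for every $x$ and $\beta\in(0,1/2)$ we have $\|P^t(x,\cdot)-\nu\|_{TV}\le\beta$ whenever*
$$t\ge\alpha^{-1}\big(\log\log(e/\nu_{\min})+\log(e/\beta)\big).$$

PROOF. Theorem 3.7 of Diaconis and Saloff-Coste (1996) gives this bound for $e^{-t(1-P)}$, with the stronger $L^2(\nu)$ distance of the density from one. Every eigenvalue $z$ of $P$ satisfies $0\le z\le e^{-(1-z)}$. Hence the corresponding distance for $P^t$ is no larger. □

The kernel of Algorithm 1 is an average of orthogonal projections, so its spectrum is nonnegative. Its Dirichlet form is $\mathcal E_Z$ divided by the number of squares.

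**5. Complexity analysis.** We now prove the main result.

THEOREM 2. *For every $\delta\in(0,1/2]$ there are positive constants $c,C,\varepsilon_0,N_0$ with the following property. Assume* (A) *and $N\ge N_0$. Let $Z$ contain at most $\varepsilon_0N$ cells at each vertex, and let $\nu$ be $\pi$ conditioned on any pattern on $Z$.*

(i) *Algorithm 1 is irreducible on the support of $\nu$, and*
$$cN^{-2}\le\alpha\le\lambda\le CN^{-2}.$$

(ii) *For every initial table and every $\beta\in(0,1/2)$, its law is within $\beta$ of $\nu$ in total variation after $CN^2\log(N/\beta)$ steps.*

We take $\varepsilon_0=\varepsilon/2$. Two auxiliary facts are needed, and their proofs are given at the end of the section.

LEMMA 7. *Let $F\subset F'$ be admissible, with $r=|F'\setminus F|\le4N$. Every pattern on $F'$ has conditional probability at least $e^{-Cr}$, given its restriction to $F$.*

LEMMA 8. *If $F$ is admissible, then free switches connect all tables with a given pattern on $F$.*

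Let $\xi>0$ be a small constant, to be chosen last. Define the *defect*
$$\Delta(F)=\max\Big\{\operatorname{Ent}(f^2)-\frac{\mathcal E_F(f)}{\xi N^2}\Big\}.$$
The maximum is over all patterns on $F$ and all $f$ with $\|f\|=1$, with everything computed under $\pi$ conditioned on the pattern. We have
$$0\le\Delta(F)\le CN^2 ,\tag{7}$$
and our aim is to show that $\Delta(Z)=0$. The constants $c,C$ below do not depend on $\xi$.

For $F\subset F'$ as in Lemma 7, the chain rule for entropy gives
$$\Delta(F)\le\Delta(F')+C|F'\setminus F| .\tag{8}$$
Indeed, $\mathcal E_{F'}\le\mathcal E_F$ and $E(f^2\mid x_{F'})\le e^{Cr}$. Thus freezing arbitrary cells reduces the defect by at most a constant per cell. The next result shows that a positive defect can be increased at a much higher rate.

PROPOSITION 1. *Suppose that $F$ is admissible, and so are $F\cup s$ and $F\cup[s]$ for every free $s$. If $\Delta(F)>0$, then some free square $s$ satisfies at least one of*
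$$\Delta(F\cup s)\ge\Delta(F)+\Big(\frac c\xi-C\Big),\qquad\Delta(F\cup[s])\ge\Delta(F)+\Big(\frac c\xi-C\Big)N .$$

PROOF. Condition on a maximizing pattern and let $f$ be a maximizer. Replacing $f$ by $|f|$, we may assume $f\ge0$. Since $\Delta(F)>0$, the function $f$ is not constant. By Lemma 8, the functions $h_s=D_sf$ are not all zero.

The function $z\mapsto z^2\log z^2$ is continuously differentiable, so the Euler–Lagrange equation holds:
$$L_Ff=\xi N^2\big(f\log f^2-\Delta(F)f\big).$$
The multiplier is identified by taking the inner product with $f$.

For distinct $y,z\ge0$, the mean value theorem gives
$$(y-z)(y\log y^2-z\log z^2)\le(y-z)^2\big(\log\max(y^2,z^2)+2\big).$$
Put $\varphi_s=(1-D_s)(f^2)$. This function has mean one. On each pair $\{x,x^s\}$ it is constant and at least $c\max(f(x)^2,f(x^s)^2)$. Taking the inner product of the Euler–Lagrange equation with $L_Ff$, we get
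$$\|L_Ff\|^2\le\xi N^2\sum_s\big[E(h_s^2\log\varphi_s)+(C-\Delta(F))\|h_s\|^2\big].\tag{9}$$

Let $\zeta=C_*/N^2$ and $C_1/N$ be the two error coefficients in (1), and put $\theta=\kappa/(2C_1)$. Distinguish two cases for each free $s$.

- If $\mathcal E_F^s(h_s)\le\theta N^3\|h_s\|^2$, set $F_s=F\cup s$ and $n_s=1$.
- Otherwise set $F_s=F\cup[s]$ and $n_s=N$.

In the first case, the negative term in (1) is at most $\frac12\kappa N^2\|h_s\|^2$. In the second case, use $\mathcal E_{F\cup s}=\mathcal E_{F_s}+\mathcal E_F^s$ and $1-\zeta-C_1/N\ge1/2$. Thus (1) implies
$$\|L_Ff\|^2\ge\sum_s\big[(1-\zeta)\mathcal E_{F_s}(h_s)+cN^2n_s\|h_s\|^2\big].\tag{10}$$

Let $H_s=E\operatorname{Ent}(h_s^2\mid x_{F_s})$. Lemma 7 gives $E(\varphi_s\mid x_{F_s})\le e^{Cn_s}$. The variational formula for entropy, applied conditionally on $x_{F_s}$, therefore gives
$$E(h_s^2\log\varphi_s)\le H_s+Cn_s\|h_s\|^2 .$$
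We have two bounds on $H_s$:
$$H_s\le\frac{\mathcal E_{F_s}(h_s)}{\xi N^2}+\Delta(F_s)\|h_s\|^2,\qquad H_s\le CN^2\|h_s\|^2 .$$
Averaging them with weights $1-\zeta$ and $\zeta$ yields
$$E(h_s^2\log\varphi_s)\le(1-\zeta)\frac{\mathcal E_{F_s}(h_s)}{\xi N^2}+\big(\Delta(F_s)+Cn_s\big)\|h_s\|^2 .$$

Insert this in (9) and compare with (10). The terms $\mathcal E_{F_s}(h_s)$ cancel, leaving
$$\sum_s\Big[\Delta(F_s)-\Delta(F)-\Big(\frac c\xi-C\Big)n_s\Big]\|h_s\|^2\ge0 .$$
Some bracket is nonnegative, as claimed. □

PROOF OF THEOREM 2. Suppose that $\Delta(Z)>0$. Starting from $F=Z$, we enlarge $F$ in rounds. Each round has two stages.

1. Apply Proposition 1. Either freeze the square $s$, which counts as one unit of *work*, or freeze $[s]$, which counts as $N$ units.
2. The *load* of a vertex is the number of its cells frozen by the first option. Freeze all cells at each live vertex whose load has reached $\varepsilon N/4$. There are at most four such vertices in a round.

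Stop when more than $\varepsilon N/2$ vertices are dead. All sets encountered, including the candidates in Proposition 1, are admissible. Indeed, at most $\varepsilon N/2+8$ vertices are dead, and any other vertex has at most
$$\varepsilon N/2+(\varepsilon N/4+2)+(\varepsilon N/2+8)\le2\varepsilon N$$
frozen cells.

After work $W$, the sum of the loads is at most $8W$. So the second stage has killed at most $32W/(\varepsilon N)$ vertices, and by (8) each of them has reduced the defect by at most $CN$. For small $\xi$, at the end of every round,
$$\Delta(F)\ge\Delta(Z)+\Big(\frac c\xi-C-\frac{32C}\varepsilon\Big)W\ge\frac{cW}{2\xi}>0 .$$
Hence Proposition 1 remains applicable until the stopping rule is met. That must happen, because $F$ grows in every round.

The number of dead vertices is at most $4W/N+32W/(\varepsilon N)$. At the stopping time, therefore, $W\ge\varepsilon^2N^2/72$ and
$$\Delta(F)\ge\frac{c\,\varepsilon^2N^2}{144\,\xi}.$$
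This contradicts (7) if $\xi$ is a sufficiently small constant.

Thus $\Delta(Z)=0$, that is, $\xi N^2\operatorname{Ent}(f^2)\le\mathcal E_Z(f)$ under $\nu$. Since there are $\Theta(N^4)$ squares, $\alpha\ge cN^{-2}$. Irreducibility is Lemma 8.

For the upper bound on $\lambda$, take $f(x)=x_e$ with $e\notin Z$. Lemma 3, applied to the indicator of the pattern, shows that the support of $\nu$ contains a regular table. By (2), that table has a free active square through $e$. So both values of $x_e$ occur, and Lemma 7 gives $\operatorname{Var}(f)\ge c$. Since $\mathcal E_Z(f)\le N^2$, we get $\lambda\le CN^{-2}$. This proves (i). Part (ii) follows from Lemma 6. □

By (i), at least $cN^2$ steps are necessary, so (ii) is optimal up to at most the logarithmic factor. The theorem also applies to any lazy reversible chain that makes the same moves with probabilities $\Theta(N^{-4})$, because the Dirichlet forms are comparable. This includes the usual version that proposes a switch by choosing two edges. We now give the two remaining proofs.

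PROOF OF LEMMA 7. Let $\sigma'$ be a pattern on $F'$ and $\sigma$ its restriction to $F$. The indicator of $\{x_F=\sigma\}$ has zero energy $\mathcal E_F$. By Lemma 3, regular tables have conditional probability at least $1/2$ given $\sigma$. So some set of regular tables with a common pattern on $F'$ has conditional probability at least $2^{-r-1}$.

Overwrite that pattern by $\sigma'$. This map is injective on the set and changes $\mu$ by a factor at most $C^r$. The resulting arrays satisfy $Q\le\frac32\eta^4$ and have a common margin vector. Its errors have total size at most $2r$. They vanish at the dead vertices of $F'$, because $\sigma'$ is attained in $\Omega$, and are at most $2\varepsilon N$ elsewhere. Lemma 2, with frozen set $F'$, restores the margins at the cost of a factor $e^{-Cr}$. □

PROOF OF LEMMA 8. First suppose that $F$ consists only of the cells at dead vertices. The free cells then form a complete bipartite or complete host. Switches connect all binary arrays with given margins on such a host [Ryser (1957), Hakimi (1963)].

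Add the other frozen cells one at a time. It suffices to pass from $F$ to an admissible $F'=F\cup\{e\}$, where $e=ij$. Condition on a pattern on $F$. Theorem 1 gives $\|L_Ff\|^2\ge\kappa N^2\mathcal E_F(f)$. By the induction hypothesis, it follows that
$$\kappa N^2\operatorname{Var}(f)\le\mathcal E_F(f).\tag{11}$$
We show that $\{x_e=1\}$ has only one component under switches avoiding $F'$. The case $x_e=0$ is symmetric.

Let $y$ be regular with $y_e=0$. Call an active square through $e$ that avoids $F$ an *exit*. By (2), there are at least $cN^2$ exits. We claim that they all lead to the same component.

Consider exits $(i,j,i_1,j_1)$ and $(i,j,i_2,j_2)$ on six distinct vertices, with $i_1j_2\notin F$. The two resulting tables differ on the alternating 6-cycle $i,j_1,i_1,j,i_2,j_2$. The chord $i_1j_2$ divides it into two squares avoiding $F'$. One of them is active, and after it is switched the other is active. So the two tables lie in the same component. Any given exit is related in this way to all but $C\varepsilon N^2$ exits. Hence any two exits are related to a common third one, which proves the claim.

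Let $\Phi(y)$ be this component. For $x_e=1$, let $\Phi(x)$ be the component of $x$. Two regular tables that differ by a switch avoiding $F$ have the same value of $\Phi$. When both have value $0$ at $e$, this follows by choosing an exit disjoint from that switch. The other cases are immediate.

Fix a component $A$ and let $\tilde A=\Phi^{-1}(A)$. Each table in $\tilde A\setminus A$ has at least $cN^2$ exits into $A$, and each table of $A$ is reached by at most $N^2$ exits. Therefore $\pi(\tilde A)\le C\pi(A)$. Lemma 3, applied to $1_A$ and $F'$, gives $\pi(A\setminus\mathcal B)\ge\pi(A)/2$.

Let $\chi$ equal one on $[0,\eta^4/2]$, vanish on $[\eta^4,\infty)$, and be linear in between. Put $h=\chi(Q)1_{\tilde A}$. A switch avoiding $F$ changes $h$ by at most $C/N^2$, and changes it only if one of its endpoints lies in $\tilde A$. Thus $\mathcal E_F(h)\le C\pi(A)$. By (11),
$$\tfrac12\pi(A)\,\pi(h=0)\le\operatorname{Var}(h)\le CN^{-2}\pi(A).$$
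So $\pi(h=0)\le CN^{-2}$. It follows that $\pi(\tilde A)\ge1/2$, and hence that every component has probability at least $c$. Any component other than $A$ would lie in $\{h=0\}$, which is impossible for large $N$. □
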